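\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\dep}{\partial}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textsc{#1.}}

\begin{document}

\title[Condensation without symmetry]{Condensation in nonlinear drift and Fokker--Planck equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study measure solutions of the drift equation $\dep_\tau f=\nabla\cdot(vf(1+f^\gamma))$ in $\Rd$, and of the bosonic Fokker--Planck equation obtained by adding linear diffusion. No symmetry is assumed. Without diffusion, for all $d\geq1$ and $\gamma>0$, we characterise the finite measures from which an entropy solution starts, prove uniqueness, and give a closed formula for the condensed mass. With diffusion, for $d\geq2$ and $d\gamma>2$, we obtain a unique continuation past blow-up and show that every solution of supercritical mass condenses in finite time. All solutions converge to the Bose--Einstein equilibrium if and only if $d\leq2+2/\gamma$. In higher dimensions the condensate never evaporates. The first problem is the vanishing diffusion limit of the second.
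\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the formation of point masses in the nonlinear drift equation
\begin{equation}\label{eq:drift}
\dep_\tau f=\nabla_v\cdot(v\,h(f)),\qquad h(s)=s(1+s^\gamma),\quad\gamma>0,
\end{equation}
where $v\in\Rd$, $\tau\geq0$ and $f\geq0$, and in its diffusive counterpart
\begin{equation}\label{eq:FP}
\dep_\tau f=\eps\Delta_v f+\nabla_v\cdot(v\,h(f)),\qquad\eps>0 .
\end{equation}

For $\gamma=1$, equation \eqref{eq:FP} is the model of Kaniadakis and Quarati \cite{KQ} for a gas of bosons. A dilation of $v$ reduces it to the case $\eps=1$, in which the Bose--Einstein distributions
\begin{equation}\label{eq:BE}
f_\theta(v)=\big(e^{\gamma(|v|^2/2+\theta)}-1\big)^{-1/\gamma},\qquad\theta\geq0,
\end{equation}
are stationary. The \emph{critical mass} $m_c=\int f_0\,dv$ is finite exactly when $d\gamma>2$. By \cite{BGT}, the minimiser of the entropy among measures of mass $M$ is
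\begin{equation}\label{eq:equilibrium}
\mu^M_{\rm eq}=\begin{cases}f_\theta\,dv\quad\text{with }\int f_\theta\,dv=M,&M\leq m_c,\\ f_0\,dv+(M-m_c)\delta_0,&M>m_c.\end{cases}
\end{equation}
The Dirac mass is called the condensate. One would like to continue solutions past blow-up in a unique way, and to decide whether the evolution produces this condensate.

Carrillo, Di Francesco and Toscani \cite{CDT} proposed \eqref{eq:drift} as a first step towards this problem. For $d=1$ and $BV$ data with compact connected support, they proved existence and uniqueness of entropy measure solutions, blow-up in finite time, and concentration of all the mass as time goes to infinity. For $d\geq2$ they constructed smooth solutions for short times. A related one-dimensional hyperbolic model, derived from the Kompaneets equation, is studied in \cite{BIP}.

With diffusion and $\gamma=1$, solutions are globally regular for $d=2$ \cite{CCLR}, and may blow up for $d=3$ \cite{To}. Carrillo, Hopf and Rodrigo \cite{CHR} gave a global theory for $d=1$ and $\gamma>2$. The closest work to ours in higher dimensions is due to Hopf \cite{Ho}. For $\gamma\geq1$ and $d\gamma>2$ she obtained measure solutions as limits along subsequences of a truncation scheme. For \emph{radial} data she showed that the limit is unique and, when $d<2+2/\gamma$, that it converges to \eqref{eq:equilibrium}. In \cite[Section 1.1]{Ho} she leaves open the uniqueness question and the convergence to equilibrium for general anisotropic data, and conjectures that new phenomena occur when $d\geq2+2/\gamma$. See \cite{BFZ} for recent well-posedness results in regimes without condensation, and \cite{CHW,TTZ} for numerical studies.

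Our first result extends the main theorem of \cite{CDT} to every dimension and to the largest possible class of data. A finite measure $\mu_0$ is the initial datum of an entropy measure solution of \eqref{eq:drift} if and only if it gives no mass to Lebesgue-null cones with the vertex removed, and the solution is then unique (Theorem \ref{thm:main}). All integrable densities are allowed, as are all finite measures when $d=1$. The condensed mass at time $\tau$ is
\begin{equation}\label{eq:intro_mass}
\max\Big\{\mu_0(E)-\big(e^{d\gamma\tau}-1\big)^{-1/\gamma}|E|\ :\ E\text{ star-shaped with respect to }0\Big\}.
\end{equation}
From this representation we obtain the exact time at which condensation starts, its exact rate, and the asymptotic profile (Theorem \ref{thm:qualitative}). The proof rests on the observation that, after the scaling of \cite{CDT}, the equation decouples into scalar conservation laws on the rays through the origin.

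We then turn to \eqref{eq:FP} with $d\geq2$ and $d\gamma>2$, and address the three questions above.
\begin{itemize}
\item We prove a comparison principle, hence uniqueness, in an intrinsically defined class of measure solutions (Theorem \ref{thm:unique}). The whole truncation scheme converges for every integrable datum (Theorem \ref{thm:exist}).
\item Every solution of mass $M>m_c$ has a condensate at all large times. If $d\leq2+2/\gamma$, every solution converges to \eqref{eq:equilibrium} in total variation (Theorem \ref{thm:longtime}). This includes the physical case $d=3$, $\gamma=1$.
\item If $d>2+2/\gamma$, the condensed mass never decreases, and there are solutions of arbitrarily small mass which do not converge to equilibrium.
\end{itemize}
Two estimates replace radial symmetry. The first shows that solutions are automatically almost radial near the origin. The second, a Harnack inequality at the scale of the truncation, turns the presence of a condensate into a pointwise lower bound for the density. Finally, we show that \eqref{eq:intro_mass} is the limit as $\eps\to0$ of the condensed mass of \eqref{eq:FP} (Theorem \ref{thm:vanishing}).

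In the diffusive case, the intrinsic class consists of curves that are locally Lipschitz in time. We prove existence in this class for smooth data. Solutions with merely integrable data are singled out by continuity, or equivalently by the scheme, and we do not claim that they are Lipschitz.

The paper is organised as follows. Section \ref{sec:rays} contains the reduction to rays. Sections \ref{sec:existence} and \ref{sec:qualitative} treat well-posedness and qualitative behaviour for \eqref{eq:drift}. Uniqueness for \eqref{eq:FP} is proved in Section \ref{sec:unique}, existence and asymptotic behaviour in Section \ref{sec:FPexist}, and the limit $\eps\to0$ in Section \ref{sec:vanishing}.

\section{Reduction to rays}\label{sec:rays}

We write $U=\Rd\setminus\{0\}$, $B_r$ for the ball of radius $r$ centred at $0$, and $\An_r=B_{2r}\setminus B_r$. The unit sphere $\Sp$ carries the surface measure $d\omega$ (the counting measure if $d=1$), and $\bar g(r)$ is the mean of $g$ over $\dep B_r$. The total variation norm is $\|\cdot\|$. Narrow convergence is convergence against bounded continuous functions. We fix a smooth, radially nonincreasing $\chi$ with $\chi=1$ on $B_1$ and $\chi=0$ outside $B_2$, and set $\chi_R=\chi(\cdot/R)$.

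As in \cite{CDT}, the mass-preserving scaling
\begin{equation}\label{eq:scaling}
f(v,\tau)=e^{d\tau}\rho(x,t),\qquad x=e^\tau v,\qquad d\gamma\,t=e^{d\gamma\tau}-1
\end{equation}
transforms \eqref{eq:drift} into
\begin{equation}\label{eq:scaled}
\dep_t\rho=\dive(x\rho^{1+\gamma}).
\end{equation}
For $x=r\omega$ with $r>0$ and $\omega\in\Sp$, we put
\begin{equation}\label{eq:xi}
a=\frac{d\gamma}{1+\gamma},\qquad\xi=\frac{r^a}{a},\qquad u(\xi,\omega,t)=r^{d/(1+\gamma)}\rho(r\omega,t).
\end{equation}
Then $\rho\,dx=u\,d\xi\,d\omega$ and $\rho^{1+\gamma}x\cdot\nabla\varphi\,dx=u^{1+\gamma}\dep_\xi\varphi\,d\xi\,d\omega$. Hence in $U$ equation \eqref{eq:scaled} reads
\begin{equation}\label{eq:burgers}
\dep_tu=\dep_\xi(u^{1+\gamma}),
\end{equation}
with $\omega$ as a parameter. An \emph{entropy solution} of \eqref{eq:burgers} in an open set $Q\subset\R^2$ is a nonnegative distributional solution $u\in L^{1+\gamma}_\loc(Q)$ such that $\dep_t|u-k|\leq\dep_\xi|u^{1+\gamma}-k^{1+\gamma}|$ for all constants $k\geq0$.

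We need two classical facts for unbounded solutions. The first is due to Kru\v{z}kov \cite{Kr} and DiPerna \cite{DP}.

\begin{lemma}[Doubling of variables]\label{lem:doubling}
Let $u$ be an entropy solution in $Q$. Let $(\pi_z)_{z\in Q}$ be a measurable family of probability measures in the variable $y\geq0$, with $\langle\pi,y^{1+\gamma}\rangle\in L^1_\loc(Q)$. If
\[
\dep_t\langle\pi,|y-k|\rangle\leq\dep_\xi\langle\pi,|y^{1+\gamma}-k^{1+\gamma}|\rangle\quad\text{in }\mathcal D'(Q)
\]
for every constant $k\geq0$, then the same inequality holds with $k$ replaced by $u$.
\end{lemma}

\begin{proof}
Take $k=u(z')$ in the inequality for $\pi$, and $k=y$ in the one for $u$. Test both with $\varphi(\frac{z+z'}2)\varrho_\delta(z-z')$, where $\varrho_\delta$ is a mollifier, integrate in the remaining variables and add. The derivatives of $\varrho_\delta$ cancel. The limit $\delta\to0$ only requires the continuity of the translations of $u$ and $u^{1+\gamma}$ in $L^1_\loc$.
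\end{proof}

The second is Lax's formula \cite{Lax} with measure data; compare Liu and Pierre \cite{LP}. Given a finite nonnegative measure $\nu$ on $\R$, set $c_\gamma=\gamma(1+\gamma)^{-1-1/\gamma}$ and
\begin{equation}\label{eq:lax}
N_\nu(\xi,t)=\min_{\eta\geq\xi}\Big\{\nu((\eta,\infty))+c_\gamma\frac{(\eta-\xi)^{1+1/\gamma}}{t^{1/\gamma}}\Big\},\qquad
u_\nu(\xi,t)=\Big(\frac{\eta(\xi,t)-\xi}{(1+\gamma)t}\Big)^{1/\gamma},
\end{equation}
where $\eta(\xi,t)$ is the largest minimiser. By strict convexity of the power, minimisers are nondecreasing in $\xi$. So, for each $t$, the minimiser is unique for all but countably many $\xi$. Comparing the minimality conditions at two times shows that minimisers are also nondecreasing in $t$.

\begin{lemma}[Lax's formula]\label{lem:lax}\leavevmode
\begin{enumerate}
\item[(i)] If $t_j\to t>0$ and $\nu_j((\eta,\infty))\to\nu((\eta,\infty))$ for a dense set of $\eta>\xi$, then $N_{\nu_j}(\xi,t_j)\to N_\nu(\xi,t)$.
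\item[(ii)] $u_\nu$ is an entropy solution in $\R\times(0,\infty)$ of mass $\nu(\R)$. It satisfies $N_\nu(\xi,t)=\int_\xi^\infty u_\nu(\cdot,t)$ and $u_\nu^{1+\gamma}\leq\nu(\R)/(\gamma t)$.
\item[(iii)] $\|(u_\nu(t)-u_{\tilde\nu}(t))_+\|_{L^1}\leq\|(\nu-\tilde\nu)_+\|$.
\item[(iv)] $u_\nu\in C((0,\infty);L^1(\R))$. As $t\to0$, $u_\nu(t)\to\nu$ narrowly, and in $L^1$ if $\nu\in L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_j$ and $F$ be the functions minimised in (i). They are uniformly coercive. Tails of measures are nonincreasing and right-continuous, so $\liminf F_j(\eta_j)\geq F(\eta)$ whenever $\eta_j\to\eta$. Moreover $F_j\to F$ on a dense set and $F$ is right-continuous. Hence the minima converge, and limit points of minimisers are minimisers.

The bound in (ii) follows by comparing the minimiser with $\eta=\xi$. For bounded integrable data the remaining assertions are classical, since the flux is $C^1$ and strictly convex \cite{Lax,Kr,Da}. For general $\nu$, let $\nu_j$ be its mollifications. By the first paragraph, $u_{\nu_j}(t)\to u_\nu(t)$ almost everywhere and boundedly. Since $N_\nu(-\infty,t)=\nu(\R)$ and $N_\nu(+\infty,t)=0$, we obtain (ii) and (iii) in the limit. The same convergence of minimisers, with conservation of mass, gives continuity in $L^1$ for $t>0$. Finally, $N_\nu(\xi,t)\to\nu((\xi,\infty))$ as $t\to0$, and the last assertion follows from (iii) by density.
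\end{proof}

\section{Existence and uniqueness of entropy measure solutions}\label{sec:existence}

The constants $u=k$ correspond to the stationary solutions $\rho_k(x)=k|x|^{-d/(1+\gamma)}$. We formulate the entropy condition by comparison with these, in the manner of \cite{AP}.

\begin{defin}[Entropy measure solutions]\label{def:entropy}
A narrowly continuous curve $(\mu_t)_{t\geq0}$ of finite nonnegative measures on $\Rd$ is an \emph{entropy measure solution} of \eqref{eq:scaled} if the following hold.
\begin{enumerate}
\item[(M)] The mass of $\mu_t$ is constant, and $\mu_t=m(t)\delta_0+\rho(\cdot,t)\,dx$ for $t>0$.
\item[(W)] $|x|\rho^{1+\gamma}\in L^1_\loc(\Rd\times(0,\infty))$, and $\dep_t\mu=\dive(x\rho^{1+\gamma})$ in $\mathcal D'(\Rd\times(0,\infty))$.
\item[(K)] $\dep_t|\rho-\rho_k|\leq\dive\big(x|\rho^{1+\gamma}-\rho_k^{1+\gamma}|\big)$ in $\mathcal D'(U\times(0,\infty))$ for all $k\geq0$.
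\end{enumerate}
\end{defin}

We call a finite nonnegative measure $\mu_0$ \emph{admissible} if $\mu_0(\{r\omega:r>0,\ \omega\in Z\})=0$ for every Borel set $Z\subset\Sp$ of surface measure zero. By disintegration, this means that in the coordinates $(\xi,\omega)$
\[
\mu_0=m_0\delta_0+\nu_\omega(d\xi)\,d\omega
\]
for a Borel family of finite measures $\nu_\omega$ on $(0,\infty)$.

\begin{thm}[Existence and uniqueness]\label{thm:main}
Let $d\geq1$ and $\gamma>0$, and let $\mu_0$ be a finite nonnegative measure on $\Rd$. An entropy measure solution with initial datum $\mu_0$ exists if and only if $\mu_0$ is admissible. It is unique, and its density is given by \eqref{eq:xi} with $u(\xi,\omega,t)=u_{\nu_\omega}(\xi,t)$. Any two solutions satisfy
\[
\|(\mu_t-\tilde\mu_t)_+\|\leq\|(\mu_0-\tilde\mu_0)_+\|.
\]
The curve $\mu_t$ is continuous in total variation for $t>0$, and also at $t=0$ if $\mu_0\in L^1(\Rd)$.
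\end{thm}

\begin{proof}
\step{Step 1: existence}
Let $\mu_0$ be admissible. Define $P(\xi,\omega)=(a\xi_+)^{1/a}\omega$ on $\R\times\Sp$, so that $P=0$ for $\xi\leq0$, and set
\[
\mu_t=m_0\delta_0+P_\#\big(u_{\nu_\omega}(\xi,t)\,d\xi\,d\omega\big).
\]
Property (M), the continuity statements and the contraction estimate follow from Lemma \ref{lem:lax} by integration in $\omega$. The same lemma gives (K), and the locally integrable bound $|x|\rho^{1+\gamma}\leq r^{1-d}\nu_\omega(\R)/(\gamma t)$. If $\varphi\in C_c^\infty(\Rd\times(0,\infty))$, then $\varphi(P(\xi,\omega),t)$ is bounded, absolutely continuous in $\xi$, and independent of $\xi$ for $\xi\leq0$. It is therefore a valid test function for the bounded integrable solution $u_{\nu_\omega}$. Integrating in $\omega$ gives (W).

\step{Step 2: the initial trace}
Let $\mu_t$ now be any entropy measure solution. By (W) and (M), for $0<s<t$,
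\begin{equation}\label{eq:infinity}
\int_s^t\!\!\int\rho^{1+\gamma}|x\cdot\nabla\chi_R|\,dx\,dt'=\int\chi_R\,d\mu_t-\int\chi_R\,d\mu_s\longrightarrow0\quad\text{as }R\to\infty.
\end{equation}
Let $\zeta(\xi)$ be smooth and nondecreasing, equal to $0$ near $\xi=0$ and to $1$ for large $\xi$. Let $\psi(\omega)\geq0$ be smooth. Test (W) with $\psi\zeta\chi_R$, let $R\to\infty$, and then send the lower time limit to $0$ by monotone convergence. For every $s>0$ we get
\[
\int\psi\zeta\,d\mu_0=\int_\Sp\psi(\omega)\Big[\int_0^\infty\zeta u(\xi,\omega,s)\,d\xi+\int_0^s\!\!\int_0^\infty\zeta'u^{1+\gamma}\,d\xi\,dt\Big]d\omega .
\]
Thus the angular marginal of $\zeta\mu_0$ is absolutely continuous. Letting $\zeta\uparrow1$, we see that $\mu_0$ is admissible. Moreover the bracket equals $\int\zeta\,d\nu_\omega$ for almost every $\omega$. Using countably many $\zeta$, we conclude that for any sequence $s_j\downarrow0$ and almost every $\omega$,
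\begin{equation}\label{eq:trace}
\int_\eta^\infty u(\xi,\omega,s_j)\,d\xi\to\nu_\omega((\eta,\infty))\quad\text{whenever $\eta>0$ is not an atom of }\nu_\omega.
\end{equation}

\step{Step 3: stability at positive times}
Testing with products and using a countable dense family of test functions and of values $k$, we find that $u(\cdot,\omega,\cdot)$ is an entropy solution of \eqref{eq:burgers} in $(0,\infty)^2$ for almost every $\omega$. If $\tilde\rho$ is the density of a second solution, Lemma \ref{lem:doubling} on each ray gives
\[
\dep_t|\rho-\tilde\rho|\leq\dive\big(x|\rho^{1+\gamma}-\tilde\rho^{1+\gamma}|\big)\quad\text{in }\mathcal D'(U\times(0,\infty)).
\]
Test with $\zeta\chi_R$. The term containing $\zeta'$ is nonpositive, and the term containing $\nabla\chi_R$ tends to zero by \eqref{eq:infinity}. Letting $\zeta\uparrow1$, we find that $\|\rho(t)-\tilde\rho(t)\|_{L^1}$ is essentially nonincreasing.

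\step{Step 4: uniqueness}
Let $s>0$ be a Lebesgue point of $t\mapsto\rho(t)\in L^1(\Rd)$. Let $\tilde\rho$ be the solution of Step 1 that starts from $\rho(s)$ at time $s$. Since $\tilde\rho(t)\to\rho(s)$ in $L^1$ as $t\downarrow s$, Step 3 gives $\rho(t)=\tilde\rho(t)$ for almost every $t>s$, and then for every $t>s$ by narrow continuity. Fix $t>0$ and take such points $s_j\downarrow0$. For almost every $\omega$ and all $\xi>0$,
\[
\int_\xi^\infty u(\cdot,\omega,t)=N_{u(\cdot,\omega,s_j)}(\xi,t-s_j)\longrightarrow N_{\nu_\omega}(\xi,t),
\]
by \eqref{eq:trace} and Lemma \ref{lem:lax}(i). This determines $\rho(t)$, and (M) determines $m(t)$.
\end{proof}

\begin{remark}
For $d=1$ every finite measure is admissible. For the data considered in \cite{CDT}, our solution coincides with theirs, because both densities come from the entropy solution of \eqref{eq:burgers} on each half-line. For $d\geq2$, the surface measure on $\dep B_1$ is admissible, whereas a Dirac mass away from the origin is not.
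\end{remark}

\section{Qualitative and asymptotic behaviour}\label{sec:qualitative}

Let $\mathcal E$ be the family of Borel sets of finite measure that contain $0$ and are star-shaped with respect to $0$. Let $R(\omega)\in[0,\infty]$ be the value of $r$ at the upper end of the support of $\nu_\omega$, with $R(\omega)=0$ if $\nu_\omega=0$. The set $\mathcal K=\{r\omega:r<R(\omega)\}$ is the essential star-shaped hull of the datum.

\begin{thm}[The condensed mass]\label{thm:qualitative}
Let $\mu_0$ be admissible, with mass $M>m_0$. Then
\begin{equation}\label{eq:mass}
m(t)=\max_{E\in\mathcal E}\big\{\mu_0(E)-(d\gamma t)^{-1/\gamma}|E|\big\}.
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(i)] Let $\Lambda=\sup\{\mu_0(E\setminus\{0\})/|E|:E\in\mathcal E,\ |E|>0\}\in(0,\infty]$ and $t^*=(d\gamma\Lambda^\gamma)^{-1}$. The function $m$ is continuous, equals $m_0$ on $[0,t^*]$, is strictly increasing on $[t^*,\infty)$, and tends to $M$. For $t>t^*$, $\rho(\cdot,t)\notin L^\infty(\Rd)$.
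\item[(ii)] As $t\uparrow\infty$, for almost every $r\omega$,
\[
(d\gamma t)^{1/\gamma}\rho(r\omega,t)\uparrow\big((R(\omega)/r)^a-1\big)_+^{1/\gamma},\qquad(d\gamma t)^{1/\gamma}(M-m(t))\uparrow|\mathcal K|\in(0,\infty].
\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $\lambda=(d\gamma t)^{-1/\gamma}$. The mass that has reached the origin along the ray $\omega$ is
\[
\nu_\omega(\R)-N_{\nu_\omega}(0,t)=\max_{\eta\geq0}\big\{\nu_\omega((0,\eta])-c_\gamma\eta^{1+1/\gamma}t^{-1/\gamma}\big\}.
\]
For $\eta=r^a/a$ the subtracted term is $\lambda r^d/d$. A set $E\in\mathcal E$ meets each ray in a segment of some length $r(\omega)$, and $|E|=\int_\Sp r(\omega)^d\,d\omega/d$. Integration in $\omega$ shows that $m(t)\geq\mu_0(E)-\lambda|E|$. Equality holds for the set defined by the largest maximisers, which depend measurably on $\omega$. This is \eqref{eq:mass}.

By \eqref{eq:mass}, $m$ is a convex nonincreasing function of $\lambda$, and $m\geq m_0$. It tends to $M$ as $\lambda\to0$, as one sees by taking balls. It tends to $m_0$ as $\lambda\to\infty$, by narrow continuity at $t=0$. By admissibility, null sets $E\in\mathcal E$ have $\mu_0(E)=m_0$, so $m>m_0$ exactly when $\lambda<\Lambda$. Convexity then forces $m$ to be strictly decreasing for $\lambda<\Lambda$.

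Write $\eta_\omega$ for the largest minimiser in \eqref{eq:lax} with $\nu=\nu_\omega$. Then
\begin{equation}\label{eq:explicit}
\rho(r\omega,t)=\lambda\big(\eta_\omega(\xi,t)/\xi-1\big)^{1/\gamma}.
\end{equation}
For $t>t^*$ we have $\eta_\omega(\xi,t)\geq\eta_\omega(0,t)>0$ on a set of directions of positive measure, so $\rho(\cdot,t)$ is unbounded. This proves (i).

The function $t\mapsto\eta_\omega(\xi,t)$ is nondecreasing and at most $\max\{\xi,R(\omega)^a/a\}$. It tends to this value, because $\nu_\omega((\eta_\omega,\infty))\leq N_{\nu_\omega}(\xi,t)\to0$. This gives the first limit in (ii). The second follows by monotone convergence, since $\int_0^R((R/r)^a-1)^{1/\gamma}r^{d-1}dr=R^d/d$.
\end{proof}

\begin{example}
If $\mu_0$ is the indicator function of a set $E\in\mathcal E$, then $m(t)=|E|\,(1-(d\gamma t)^{-1/\gamma})_+$. For an interval this is the explicit example of \cite{CDT}.
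\end{example}

\begin{remark}
The scaling \eqref{eq:scaling} transfers Theorems \ref{thm:main} and \ref{thm:qualitative} to \eqref{eq:drift}. Formula \eqref{eq:mass} becomes \eqref{eq:intro_mass}, and $e^{d\tau}(M-m)\to|\mathcal K|$. Strict monotonicity of $m$ after $t^*$ also holds for data with disconnected support, contrary to what is suggested in \cite[Section 6]{CDT}.
\end{remark}

\section{The equation with diffusion: uniqueness}\label{sec:unique}

In this section $d\geq2$, $d\gamma>2$ and $\eps=1$. We write $Lf=\Delta f+\dive(vh(f))$ and
\[
p=\frac2\gamma,\qquad\beta=2+p-d,\qquad
\kappa=\begin{cases}p^{1/\gamma}&\text{if }\beta>0,\\(p/(1+\gamma))^{1/\gamma}&\text{if }\beta=0,\\0&\text{if }\beta<0.\end{cases}
\]
Note that $|v|^pf_0(v)\to p^{1/\gamma}$ as $v\to0$.

\begin{defin}[Strong measure solutions]\label{def:strong}
A curve $\mu_\tau=m(\tau)\delta_0+f(\cdot,\tau)\,dv$, $\tau\geq0$, of finite nonnegative measures is a \emph{strong measure solution} of \eqref{eq:FP} if the following hold.
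\begin{enumerate}
\item[(S1)] $\mu_\tau$ has constant mass. In total variation it is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$.
\item[(S2)] $f\in C^{2,1}(U\times(0,\infty))$ solves $\dep_\tau f=Lf$, and $f(\cdot,\tau)$ is bounded outside $B_1$ for each $\tau>0$.
\item[(S3)] If $\tau>0$ and $m(\tau)>0$, then $\liminf_{v\to0}|v|^pf(v,\tau)\geq\kappa$.
\end{enumerate}
\end{defin}

Condition (S3) says that a condensate can only coexist with a saturated density. It is void when $\beta<0$.

\begin{thm}[Comparison and uniqueness]\label{thm:unique}
For two strong measure solutions, $\tau\mapsto\|(\mu^2_\tau-\mu^1_\tau)_+\|$ is nonincreasing. In particular, a strong measure solution is determined by its initial datum. If $\beta<0$, the condensed mass of every strong measure solution is nondecreasing.
\end{thm}

The proof rests on two lemmas at fixed time. Both use Kato's inequality: for nonnegative $f_1,f_2\in C^2(U)$,
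\begin{equation}\label{eq:kato}
\Delta(f_2-f_1)_++\dive\big(v\,(h(f_2)-h(f_1))_+\big)\geq\mathbf 1_{\{f_2>f_1\}}(Lf_2-Lf_1)\quad\text{in }\mathcal D'(U).
\end{equation}
The first lemma combines a truncation estimate in the style of \cite{BG} with a comparison between $f$ and its reflections. Reflections are a classical source of asymptotic symmetry at isolated singularities; see \cite{CGS}.

\begin{lemma}[Asymptotic isotropy]\label{lem:iso}
Let $f\in C^2(U)\cap L^1(\Rd)$ be positive, with $q:=Lf\in L^1(U)$. Then
\[
\int_{B_1}\frac{|f(v)-\bar f(|v|)|}{|v|^2}\,dv<\infty .
\]
\end{lemma}

\begin{proof}
Constants may depend on $f$. We write $h$ for $h(f)$ and $J=\nabla f+vh$, so that $\dive J=q$.

\step{Step 1: preliminary bounds}
Since $q\in L^1$, the flux $r^{d-1}(\bar f'+r\bar h)$ is bounded for $r\leq1$. Multiply it by $r$ and integrate over $(\delta,1)$. This gives $\int_\delta^1r^{d+1}\bar h\,dr\leq C+\delta^d\bar f(\delta)$. As $f\in L^1$, we have $\liminf_{\delta\to0}\delta^d\bar f(\delta)=0$, and so $|v|^2h\in L^1(B_1)$.

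Let $\Psi(s)=\gamma^{-1}\log(1+s^{-\gamma})$ and $\Theta=\Psi(f)-|v|^2/2$. Since $\Psi'(s)=-1/h(s)$, we have $J=-h\nabla\Theta$. Also $h(s)\Psi(s)^2\leq C(1+s^{(1-\gamma)_+})$, and for $\gamma<1$ H\"older's inequality gives $\int_{\An_r}f^{1-\gamma}\leq Cr^{d\gamma}$. Using $d\geq2$ and $d\gamma>2$, we get
\begin{equation}\label{eq:theta}
\int_{\An_r}h\Theta^2\leq2\int_{\An_r}h\Psi(f)^2+Cr^2\int_{\An_r}|v|^2h\leq Cr^2\qquad(r\leq1/2).
\end{equation}

\step{Step 2: the flux on small annuli}
For $c>0$ let $T(\Theta)=\Theta/(c+|\Theta|)$. Then $|T|\leq1$, $T'=c/(c+|\Theta|)^2$ and $T^2/T'=\Theta^2/c$. Let $\zeta_\delta$ be the radial function that equals $0$ in $B_{\delta^2}$, equals $1$ outside $B_\delta$, and is affine in $\log|v|$ in between. Test $\dive J=q$ with $T(\Theta)\chi^2\zeta_\delta^2$, and apply Young's inequality to the term containing $\nabla\zeta_\delta$:
\[
\frac12\int hT'|\nabla\Theta|^2\chi^2\zeta_\delta^2\leq\|q\|_{L^1}+2\int|J||\nabla\chi|+\frac2c\int h\Theta^2|\nabla\zeta_\delta|^2 .
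\]
Summing \eqref{eq:theta} over dyadic annuli shows that the last integral is $O(1/|\log\delta|)$. Hence $\int_{B_1}hT'|\nabla\Theta|^2\leq C$, with $C$ independent of $c$. Take $c=Kr^2$. By the Cauchy--Schwarz inequality and \eqref{eq:theta},
\[
\Big(\int_{\An_r}|J|\Big)^2\leq C\int_{\An_r}h\,\frac{(c+|\Theta|)^2}{c}\leq CK\int_{\An_r}|v|^2h+\frac CK .
\]
Letting $r\to0$ and then $K\to\infty$, we obtain $\int_{\An_r}|J|\to0$. The components of $J$ and $\nabla f$ tangent to spheres coincide, so the $L^1$ Poincar\'e inequality on $\Sp$ yields
\begin{equation}\label{eq:nodipole}
\int_{\An_r}|f-\bar f|=o(r)\quad\text{as }r\to0 .
\end{equation}

\step{Step 3: reflections}
For $e\in\Sp$ let $f^e(v)=f(v-2(v\cdot e)e)$ and $H=\{v\cdot e>0\}$. Put $w=|f-f^e|$ and $z=|h(f)-h(f^e)|$. The operator $L$ commutes with reflections, so \eqref{eq:kato} gives $-\Delta w-\dive(vz)\leq|q|+|q^e|$. For $0<2r<\delta<1$ we test this inequality in $H$ with
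\[
\psi(v)=\chi(v)\,(1-\chi_r(v))\,\frac{v\cdot e}{\max\{|v|,\delta\}} .
\]
Both $\psi$ and $w$ vanish on $\dep H$, and $0\leq\psi\leq1$ in $H$. Therefore
\[
\langle-\Delta\psi,w\rangle_H+\int_Hz\,v\cdot\nabla\psi\leq\|q\|_{L^1}.
\]
The region $|v|\geq1$ contributes a bounded amount. In $H\cap B_1$ we have $v\cdot\nabla\psi\geq0$. Moreover $v\cdot e$ is harmonic, $-\Delta(v\cdot e/|v|)=(d-1)\,v\cdot e/|v|^3$, and the radial derivative of $\psi$ jumps down across $\dep B_\delta$. Thus
\[
-\Delta\psi\geq(d-1)\frac{v\cdot e}{|v|^3}\mathbf 1_{\{|v|>\delta\}}-\frac C{r\delta}\mathbf 1_{\An_r}\quad\text{in }H\cap B_1.
\]
We have $\int_{H\cap\An_r}w\leq\int_{\An_r}|f-\bar f|$. By \eqref{eq:nodipole} we may let $r\to0$, and then $\delta\to0$, to get
\begin{equation}\label{eq:reflection}
\int_{B_1}|f-f^e|\,\frac{|v\cdot e|}{|v|^3}\,dv\leq C\quad\text{uniformly in }e\in\Sp .
\end{equation}

The substitution $\omega'=\omega-2(\omega\cdot e)e$ has Jacobian $2(2|\omega\cdot e|)^{d-2}$, and $|\omega-\omega'|=2|\omega\cdot e|$. Integrating \eqref{eq:reflection} in $e$ therefore gives
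\[
\int_0^1r^{d-3}\int_\Sp\int_\Sp|f(r\omega)-f(r\omega')|\,|\omega-\omega'|^{3-d}\,d\omega\,d\omega'\,dr<\infty .
\]
The weight is bounded below on $\{|\omega-\omega'|\geq1/2\}$. For any $\omega$ and $\omega'$, the points at distance at least $1/2$ from both form a set whose measure is bounded below. The triangle inequality through such points removes the weight, and the lemma follows.
\end{proof}

\begin{lemma}[Sources at the origin]\label{lem:source}
Let $f_1,f_2\in C^2(U)\cap L^1(\Rd)$ be nonnegative and bounded outside $B_1$, with $Lf_i\in L^1(U)$. Set $w=(f_2-f_1)_+$ and $I=\int_{\{f_2>f_1\}}(Lf_2-Lf_1)$.
\begin{enumerate}
\item[(a)] If $I>0$, then $\bar w(r)\geq c\,r^{2-d}$ for some $c>0$ and all small $r$.
\item[(b)] If $\liminf_{v\to0}|v|^pf_1(v)\geq\kappa$, then $I\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $I>0$, and let $z=(h(f_2)-h(f_1))_+$. We integrate \eqref{eq:kato} over $\{|v|>r\}$ against $\chi_R$ and let $R\to\infty$, which is allowed because $w$ and $z$ are integrable outside $B_1$. We obtain $c,r_0>0$ such that
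\begin{equation}\label{eq:ode}
-\bar w'(r)\geq c\,r^{1-d}+r\bar z(r)\quad\text{for a.e. }r\in(0,r_0).
\end{equation}
Integration over $(r,2r)$ gives (a).

Next, $z\geq w^{1+\gamma}$, so Jensen's inequality and \eqref{eq:ode} give $(\bar w^{-\gamma})'\geq\gamma r$. Hence $W(r)=r^p\bar w(r)$ satisfies $0<W\leq p^{1/\gamma}$ on $(0,r_0)$. By convexity we also have $z\geq(1+\gamma)f_1^\gamma w$. Under the hypothesis of (b), for any $\delta>0$ and all small $r$, inequality \eqref{eq:ode} then gives
\[
-rW'\geq\big((1+\gamma)\kappa^\gamma-p-\delta\big)W+c\,r^\beta .
\]
If $\beta>0$, the coefficient of $W$ is $2-\delta$. If $\beta=0$, it is $-\delta$, and the right-hand side is at least $c/2$ when $\delta$ is small. If $\beta<0$, the right-hand side tends to $+\infty$ as $r\to0$. In each case $W$ is unbounded near $r=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
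By (S1) and Fatou's lemma, $Lf_i=\dep_\tau f_i$ is bounded in $L^1(U)$, locally uniformly in $\tau>0$. Since $U$ is connected, the strong maximum principle shows that each $f_i(\cdot,\tau)$ is positive or identically zero. So the hypotheses of Lemma \ref{lem:source} hold at every $\tau>0$, and so does the conclusion of Lemma \ref{lem:iso} for each $f_i$.

The functions $X=\int(f_2-f_1)_+$ and $Y=\int(f_1-f_2)_+$ are locally Lipschitz. Almost everywhere, $X'$ is the quantity $I$ of Lemma \ref{lem:source}, and $Y'$ is the same quantity with the indices exchanged. By conservation of mass, $c_0=X-Y+m_2-m_1$ is constant. Hence
\[
D:=\|(\mu^2_\tau-\mu^1_\tau)_+\|=X+(m_2-m_1)_+=\max\{X,\,Y+c_0\}.
\]
Where $m_1>m_2$, we have $m_1>0$, and $D'=X'\leq0$ by (S3) and Lemma \ref{lem:source}(b). Where $m_2>m_1$, we have $D'=Y'\leq0$ in the same way.

Almost everywhere on $\{m_1=m_2\}$ we have $D'=X'=Y'$. Suppose that this value is positive. The inequality
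\[
\min\big\{\overline{(f_2-f_1)_+},\ \overline{(f_1-f_2)_+}\big\}\leq\overline{|f_1-\bar f_1|}+\overline{|f_2-\bar f_2|}
\]
holds at every radius, as one checks according to the sign of $\bar f_2-\bar f_1$. By Lemma \ref{lem:source}(a), the left-hand side is at least $c\,r^{2-d}$ for small $r$. By Lemma \ref{lem:iso}, the right-hand side is integrable near $0$ against $r^{d-3}dr$. This is impossible, so $D'\leq0$ almost everywhere.

Finally, if $\beta<0$, Lemma \ref{lem:source}(b) with $f_1=0$ shows that $\int f_2$ is nonincreasing.
\end{proof}

\section{The equation with diffusion: existence and asymptotic behaviour}\label{sec:FPexist}

We use the truncation scheme of \cite{Ho}. Fix a function $b$ that is smooth and positive on $(0,\infty)$, equal to $s^\gamma$ on $[0,1]$, and constant on $[2,\infty)$. For $n\geq1$ let $h_n(s)=s(1+n^\gamma b(s/n))$, and consider
\begin{equation}\label{eq:trunc}
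\dep_\tau f^n=\eps\Delta f^n+\dive(vh_n(f^n)),\qquad f^n(\cdot,0)=f_I .
\end{equation}
The function $h_n$ is $C^1$ and globally Lipschitz, and $h_n=h$ on $[0,n]$. By standard parabolic theory, for $0\leq f_I\in C_c^\infty(\Rd)$ with $f_I\not\equiv0$ there is a unique global solution with Gaussian decay, smooth and positive for $\tau>0$. The flow conserves mass, commutes with rotations, and does not increase $\|(f^n-\tilde f^n)_+\|_{L^1}$. It therefore extends by density to $L^1_+(\Rd)$.

The first two estimates below follow the approach of \cite{Ho}. We need them uniformly in $\eps$.

\begin{lemma}[Uniform estimates]\label{lem:estimates}
Let $d\geq1$, $\gamma>0$ and $0\leq f_I\in C_c^\infty(\Rd)$. There is $C$ such that, for all large $n$, all $\eps\in(0,1]$ and all $\tau>0$,
\begin{equation}\label{eq:estimates}
\|\dep_\tau f^n\|_{L^1}\leq C,\qquad f^n\leq C|v|^{-d}e^{-|v|^2/4},\qquad\int_{B_1}|v|^2h_n(f^n)\,dv\leq C .
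\end{equation}
\end{lemma}

\begin{proof}
Contraction and Kato's inequality give, for $n\geq\sup f_I$,
\[
\|f^n(\tau+s)-f^n(\tau)\|_{L^1}\leq\|f^n(s)-f_I\|_{L^1}\leq s\,\|\eps\Delta f_I+\dive(vh(f_I))\|_{L^1}.
\]
This is the first estimate. Integrating the equation over $B_r$, we deduce
\begin{equation}\label{eq:flux}
r^{d-1}\big|\eps\,\dep_r\overline{f^n}+r\,\overline{h_n(f^n)}\big|\leq C .
\end{equation}
Multiplying by $r$ and integrating over $(0,1)$ gives the third estimate.

Let $g^n\geq f^n$ be the solution with a radial datum $g_I\in C_c^\infty$ such that $g_I\geq f_I$. By \eqref{eq:flux} for $g^n$, and since $h_n(s)\geq s$, we have $\dep_rg^n<0$ wherever $g^n>Cr^{-d}$. So if $g^n(r)>C(r/2)^{-d}$, then $g^n\geq g^n(r)$ on $[r/2,r]$. Conservation of mass now gives $g^n\leq C'r^{-d}$.

Finally, let $f_I$ be supported in $B_R$, and let $F(r)$ solve $\eps F'+rh_n(F)=0$ with $F(R)=\sup f_I$. Then $F$ is a stationary solution lying above $f_I$. Hence $f^n\leq F\leq(\sup f_I)\,e^{-(r^2-R^2)/2}$ for $r\geq R$.
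\end{proof}

For the rest of this section, $d\geq2$, $d\gamma>2$ and $\eps=1$. We shall use H\"older's inequality in the form
\begin{equation}\label{eq:holder}
\int_{B_r}g\leq Cr^{\frac{d\gamma-2}{1+\gamma}}\Big(\int_{B_r}|v|^2g^{1+\gamma}\Big)^{\frac1{1+\gamma}},\qquad g\geq0.
\end{equation}

\begin{thm}[Existence and convergence of the scheme]\label{thm:exist}
For every $f_I\in L^1_+(\Rd)$ and $\tau\geq0$, the whole sequence $f^n(\tau)$ converges narrowly, and in $L^1(\Rd\setminus B_r)$ for every $r>0$, to a measure $\mu_\tau=m(\tau)\delta_0+f(\cdot,\tau)\,dv$. The limit does not depend on $b$ and is continuous in total variation. The density $f$ solves \eqref{eq:FP} in $\mathcal D'(U\times(0,\infty))$, and
\[
\|(\mu_\tau-\tilde\mu_\tau)_+\|\leq\|(f_I-\tilde f_I)_+\|_{L^1}.
\]
If $f_I\in C_c^\infty(\Rd)$, then $\mu_\tau$ is the unique strong measure solution with datum $f_I$. If in addition $\beta>0$, then $\lim_{v\to0}|v|^pf(v,\tau)=p^{1/\gamma}$ whenever $m(\tau)>0$.
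\end{thm}

\begin{proof}
Until Step 5 we assume that $f_I\in C_c^\infty$ and $f_I\not\equiv0$.

\step{Step 1: compactness}
By \eqref{eq:estimates}, the truncation is inactive on any compact subset of $U$ for large $n$. The interior De Giorgi--Nash and Schauder estimates \cite{LSU} bound $f^n$ in $C^{2+\sigma,1+\sigma/2}$ there for some $\sigma>0$, uniformly for $\tau$ bounded away from $0$. So a subsequence converges in $C^{2,1}_\loc(U\times(0,\infty))$ to some $f$. By \eqref{eq:estimates}, it also converges in $C([0,T];L^1(\Rd\setminus B_r))$ for all $r,T>0$. The remaining mass concentrates at the origin and defines $m(\tau)$. The limit $\mu_\tau$ satisfies (S2). It is globally Lipschitz by lower semicontinuity of the norm, so it satisfies (S1). It remains to prove (S3) when $\beta\geq0$.

\step{Step 2: the core of the condensate}
Suppose that $m>0$ on $[\tau_0,\tau_1]$, where $0<\tau_0<\tau_1\leq\tau_0+1$. Then $m\geq4\delta>0$ on a slightly larger interval $\mathcal I$. Put $\ell=n^{-\gamma/2}$. We claim that, for every sufficiently large $K$ and all large $n$,
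\begin{equation}\label{eq:core}
f^n>n\quad\text{on }\overline{B_{K\ell}}\times[\tau_0,\tau_1].
\end{equation}
By \eqref{eq:holder} and \eqref{eq:estimates}, we can fix $r<1$ such that $\int_{B_r}f^n\mathbf 1_{\{f^n\leq n\}}\leq\delta$. Since $h_n(s)\geq c\,n^\gamma s$ for $s\geq n$, we also have
\[
\int_{B_r\setminus B_{K\ell}}f^n\mathbf 1_{\{f^n>n\}}\leq\frac C{(K\ell)^2n^\gamma}=\frac C{K^2}\leq\delta
\]
for large $K$. For large $n$, $\int_{B_r}f^n\geq3\delta$ on $\mathcal I$. Hence $\int_{B_{K\ell}}f^n\geq\delta$ on $\mathcal I$.

For $\tau\in[\tau_0,\tau_1]$, the function $F(y,s)=\ell^df^n(\ell y,\tau+\ell^2s)$ solves
\[
\dep_sF=\dive(\nabla F+VF),\qquad V=y\,\big(\ell^2+b(f^n/n)\big).
\]
The field $V$ is bounded on $B_{2K}\times(-2,1)$ independently of $n$ and $\tau$. The parabolic Harnack inequality for equations with bounded coefficients \cite{AS} gives $\sup_{B_K}F(\cdot,-1)\leq C_K\inf_{B_K}F(\cdot,0)$. So $f^n(\cdot,\tau)\geq c\,\ell^{-d}=c\,n^{d\gamma/2}$ on $B_{K\ell}$, with $c>0$ independent of $n$ and $\tau$. Since $d\gamma>2$, this proves \eqref{eq:core}.

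\step{Step 3: a barrier}
Let $G(\phi)=\phi^{1+\gamma}-p\phi$. For a positive function $\phi$ of $s=\log r$, direct computation gives
\begin{equation}\label{eq:log}
r^{p+2}L(r^{-p}\phi)=(\phi'+G(\phi))'-\beta(\phi'+G(\phi))+r^2\big((d-p)\phi+\phi'\big).
\end{equation}
Fix $0<A<\kappa$. For $\alpha>0$ and $\tau_0<\tau\leq\tau_1$, set
\[
\underline f=r^{-p}\phi,\qquad\phi=A\big(1-(r/R)^\alpha\big),\qquad R^2=\alpha(\tau-\tau_0),\qquad0<r<R .
\]
Then $\phi'=-\alpha(A-\phi)$, $\phi''=-\alpha^2(A-\phi)$ and $\dep_\tau\phi=\alpha^2(A-\phi)/(2R^2)$. Since $r^2\leq R^2\leq\alpha$ and $d>p$, we find
\[
r^{p+2}(L\underline f-\dep_\tau\underline f)\geq\alpha(A-\phi)\big(\beta-3\alpha-G'(\phi)\big)-\beta G(\phi).
\]
We claim that the right-hand side is nonnegative for $0\leq\phi\leq A$, if $\alpha=\alpha(A,d,\gamma)$ is small. If $\beta=0$, this holds because $A<\kappa$ means that $G'<0$ on $[0,A]$. If $\beta>0$, then $G<0$ on $(0,A]$ and $G'(0)=-p$. Both terms are then nonnegative near $\phi=0$, and elsewhere the second term dominates the first, which is $O(\alpha)$.

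Take $K\geq A^{\gamma/2}$, so that $\underline f\leq n$ for $r\geq K\ell$. Consider $(\underline f-f^n)_+$ in the region $K\ell<r<R(\tau)$, which is empty for $\tau$ near $\tau_0$. This function vanishes near the inner boundary by \eqref{eq:core}, and near the outer boundary because $f^n>0$. On its support the truncation is inactive. By \eqref{eq:kato} its integral is nonincreasing in time, hence zero. Letting $n\to\infty$, we obtain
\begin{equation}\label{eq:lower}
f(v,\tau_1)\geq A|v|^{-p}\Big(1-\Big(\frac{|v|^2}{\alpha(\tau_1-\tau_0)}\Big)^{\alpha/2}\Big)_+ .
\end{equation}
Since $m$ is continuous and $A<\kappa$ is arbitrary, (S3) follows. By Theorem \ref{thm:unique}, the limit depends neither on the subsequence nor on $b$.

\step{Step 4: the profile}
Let $\beta>0$, and let $g\geq f$ be the limit of the radial majorants $g^n$. By \eqref{eq:flux}, the function $\phi=r^pg$ satisfies $\phi'+G(\phi)\leq Ce^{\beta s}$. Suppose that $\phi(s_0)>p^{1/\gamma}+\delta$, with $s_0$ sufficiently negative in terms of $\delta>0$. Then $\phi'\leq-G(\phi)/2<0$ for all $s\leq s_0$. As $1/G$ is integrable at infinity, $\phi$ blows up at a finite value of $s$, which is impossible. So $\limsup_{v\to0}|v|^pf\leq p^{1/\gamma}$, and (S3) gives the limit.

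\step{Step 5: integrable data}
The contraction estimate holds for \eqref{eq:trunc} uniformly in $n$, and for strong measure solutions by Theorem \ref{thm:unique}. The convergence and continuity statements therefore extend to $L^1_+$ by density. For two smooth data, test Kato's inequality with a radially nondecreasing cut-off $\zeta$ that vanishes near the origin and equals $1$ at infinity. This gives
\[
\int_0^T\!\!\int|h(f)-h(\tilde f)|\,v\cdot\nabla\zeta\leq C_{\zeta,T}\|f_I-\tilde f_I\|_{L^1}.
\]
So $h(f)$ converges in $L^1_\loc(U\times(0,\infty))$ under approximation of the datum, and the equation passes to the limit.
\end{proof}

We now describe the large time behaviour. We extend \eqref{eq:BE} by setting $f_\infty=0$.

\begin{thm}[Condensation and relaxation]\label{thm:longtime}
Let $f_I\in L^1_+(\Rd)$ have mass $M>0$. As $\tau\to\infty$, the solution of Theorem \ref{thm:exist} converges in total variation to $f_\theta\,dv+m_\infty\delta_0$, for some $\theta\in[0,\infty]$ and $m_\infty\geq(M-m_c)_+$. In particular, if $M>m_c$ then $m(\tau)>0$ for all large $\tau$. Moreover, the following hold.
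\begin{enumerate}
\item[(i)] If $d\leq2+2/\gamma$, the limit is $\mu^M_{\rm eq}$.
\item[(ii)] If $d>2+2/\gamma$, then $m$ is nondecreasing, and for every $M>0$ there are smooth data of mass $M$ with $m_\infty>0$. For $M\leq m_c$ these solutions do not converge to $\mu^M_{\rm eq}$.
\end{enumerate}
\end{thm}

\begin{proof}
The family of measures $f_\theta\,dv+k\delta_0$ is closed in total variation. By contraction, it therefore suffices to treat $f_I\in C_c^\infty$ of mass $M$.

\step{Step 1: a limit point}
Define $\Phi_n$ by $\Phi_n''=1/h_n$ and $\Phi_n(0)=\Phi_n'(1)=0$. The usual entropy inequality for \eqref{eq:trunc} is
\[
\frac d{d\tau}\int\Big(\Phi_n(f^n)+\frac{|v|^2}2f^n\Big)\leq-\int\frac{|\nabla f^n+vh_n(f^n)|^2}{h_n(f^n)} .
\]
The initial entropy is independent of $n$ for large $n$. Since $\Phi_n'(s)\geq\min\{\log s,0\}$, the integrand on the left is at least $-e^{-|v|^2/2}$. So \eqref{eq:estimates} and Fatou's lemma give
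\[
\int_0^\infty\!\!\int_U\frac{|\nabla f+vh(f)|^2}{h(C|v|^{-d})}\,dv\,d\tau<\infty .
\]
Choose $\tau_k\to\infty$ along which the inner integral tends to zero. By the interior estimates, \eqref{eq:estimates} and \eqref{eq:holder}, we may assume that $f(\tau_k)\to\tilde f$ in $C^1_\loc(U)$ and in $L^1(\Rd)$. Then $\nabla\tilde f+vh(\tilde f)=0$ in the connected set $U$, so $\tilde f=f_\theta$ for some $\theta\in[0,\infty]$. Also $m(\tau_k)\to m_\infty:=M-\int f_\theta\geq(M-m_c)_+$.

\step{Step 2: identification and convergence}
Let $\beta\geq0$ and $m_\infty>0$. Since $m$ is globally Lipschitz, it is positive on $[\tau_k-s,\tau_k]$ for a fixed $s\in(0,1]$ and all large $k$. Then \eqref{eq:lower} shows that $f_\theta$ is unbounded, so $\theta=0$. Thus for $\beta\geq0$ the limit point is $\mu^M_{\rm eq}$, whether or not $m_\infty$ vanishes.

For every value of $\beta$, the limit point is therefore a stationary strong measure solution. By Theorem \ref{thm:unique}, its distance from $\mu_\tau$ is nonincreasing, so the whole curve converges.

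\step{Step 3: permanent condensates}
Let $\beta<0$. Then $m$ is nondecreasing by Theorem \ref{thm:unique}, and it remains to find data for which $m$ is not identically zero. We adapt the virial argument of \cite{To}. Let $E_0=\int|v|^2f_I$ and $T=E_0/M$. From
\[
\frac d{d\tau}\int|v|^2f^n=2dM-2\int|v|^2h_n(f^n)
\]
and Fatou's lemma, there is $\tau\leq T$ at which $\int|v|^2f\leq(2d+1)E_0$ and $\int|v|^2f^{1+\gamma}\leq(d+1)M$. At this time, \eqref{eq:holder} gives
\[
\int f\leq Cr^{\frac{d\gamma-2}{1+\gamma}}M^{\frac1{1+\gamma}}+(2d+1)E_0\,r^{-2}\quad\text{for all }r>0.
\]
Choosing first $r$ and then $E_0$ small makes the right-hand side less than $M$. Hence $m(\tau)>0$.
\end{proof}

\begin{remark}
For the Kaniadakis--Quarati model, $\gamma=1$, every solution converges to equilibrium in dimensions $3$ and $4$. Condensation is irreversible in all dimensions $d\geq5$.
\end{remark}

\section{The vanishing diffusion limit}\label{sec:vanishing}

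We write $f^{n,\eps}$ for the solution of \eqref{eq:trunc}. For $d\geq2$ and $d\gamma>2$, its limit as $n\to\infty$ exists for every $\eps$, by Theorem \ref{thm:exist} and a dilation of $v$. We denote this limit by $\mu^\eps_\tau$. Let $\mu^0_\tau$ be the solution of Theorem \ref{thm:main} with the same datum, written in the variables $(v,\tau)$.

\begin{thm}[Vanishing diffusion]\label{thm:vanishing}
Let $d\geq1$, $\gamma>0$, $f_I\in L^1_+(\Rd)$ and $\tau>0$. As $n\to\infty$ and $\eps\to0$, at any relative rate, $f^{n,\eps}(\tau)\to\mu^0_\tau$ narrowly and in $L^1(\Rd\setminus B_r)$ for every $r>0$. If $d\geq2$ and $d\gamma>2$, then $\|\mu^\eps_\tau-\mu^0_\tau\|\to0$ as $\eps\to0$. In particular $\mu^\eps_\tau(\{0\})$ converges to \eqref{eq:intro_mass} with $\mu_0=f_I\,dv$.
\end{thm}

\begin{proof}
All the flows involved are contractions, so we may assume that $f_I\in C_c^\infty$. Take $(n_j,\eps_j)\to(\infty,0)$, and let $\rho^j$ and $u^j$ correspond to $f^{n_j,\eps_j}$ through \eqref{eq:scaling} and \eqref{eq:xi}. By \eqref{eq:estimates}, on compact subsets of $U\times[0,\infty)$ the $\rho^j$ are uniformly bounded and, for large $j$, solve
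\[
\dep_t\rho^j=\dive\big(x(\rho^j)^{1+\gamma}\big)+\tilde\eps_j\Delta\rho^j,\qquad\tilde\eps_j=\eps_je^{(2-d\gamma)\tau}.
\]
Kato's inequality gives
\[
\dep_t|\rho^j-\rho_k|\leq\dive\big(x|(\rho^j)^{1+\gamma}-\rho_k^{1+\gamma}|\big)+\tilde\eps_j\big(\Delta|\rho^j-\rho_k|+|\Delta\rho_k|\big).
\]
The last term tends to zero in distributions. So any Young measure $\pi$ generated by a subsequence of $u^j$ satisfies the hypothesis of Lemma \ref{lem:doubling} on almost every ray.

Let $\rho$ and $u$ correspond to $\mu^0$. We argue as in Step 3 of the proof of Theorem \ref{thm:main}, using the Gaussian bound in \eqref{eq:estimates} to control $\pi$ at infinity. It follows that
\[
\mathcal D(t)=\int_\Sp\int_0^\infty\langle\pi,|y-u|\rangle\,d\xi\,d\omega
\]
is essentially nonincreasing. As $t\to0$, we have $\rho(t)\to f_I$ in $L^1$, and also $\rho^j(t)\to f_I$ in $L^1$ uniformly in $j$, by the first estimate in \eqref{eq:estimates}. Hence $\mathcal D=0$, and $\rho^j\to\rho$ in $L^1_\loc(U\times(0,\infty))$.

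The Lipschitz and tail bounds in \eqref{eq:estimates} upgrade this to convergence in $L^1(\Rd\setminus B_r)$ at each time. Conservation of mass then gives narrow convergence.

Finally, let $d\geq2$ and $d\gamma>2$. By what we have just proved, the densities of $\mu^\eps_\tau$ converge in $L^1(\Rd\setminus B_r)$ for every $r>0$. By \eqref{eq:estimates} and \eqref{eq:holder}, their integrals over $B_r$ tend to zero with $r$, uniformly in $\eps$. So the densities converge in $L^1(\Rd)$, and by conservation of mass the atoms converge as well.
\end{proof}

\end{document}
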